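\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\PSL}{\mathrm{PSL}_2}
\newcommand{\Diff}{\mathrm{Diff}}

\begin{document}

\begin{center} {\bf {\Large Denjoy Alternative for Subgroups of $\PSL(\R)$\\[4pt] in Class $C^1$}} \end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center} {\small ABSTRACT: We prove that Denjoy's theorem holds in class $C^1$ for every dense subgroup of $\PSL(\R)$. If the subgroup has algebraic entries, the conjugacy is absolutely continuous and preserves multipliers. As a consequence, $C^1$ actions of irreducible higher rank lattices on the circle are classified up to conjugacy. We also prove a smoothability alternative for groups of piecewise projective homeomorphisms with algebraic pieces.} \end{center}

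\bigskip

\section{Introduction}

Denjoy [D] showed that a $C^2$ diffeomorphism of the circle which is semi-conjugate to an irrational rotation is conjugate to it, and that this is false in class $C^1$. The same question makes sense for any minimal group action.

\begin{defn}
Let a group $\Delta$ act minimally on a line or a circle $\Omega$ through a homomorphism $\rho$. A {\em $C^1$ model} of this action is an action $\phi:\Delta\to\Diff^1_+(N)$, where $N$ is a line or a circle respectively, together with a continuous surjection $\pi:N\to\Omega$ whose fibers are points or compact intervals and which satisfies $\pi\circ\phi(d)=\rho(d)\circ\pi$ for all $d\in\Delta$. The model is {\em exceptional} if $\pi$ is not injective.
\end{defn}

In [Ak], after proving the Girth Alternative for $PL_o(I)$, Akhmedov asks whether some finitely generated subgroup of $PL_o(I)$ fails to embed into $\Diff_+(I)$. Navas asks more generally which groups of piecewise projective homeomorphisms can be made $C^1$ ([N], Question 12). By a theorem of Brum, Matte Bon, Rivas and Triestino [BMRT], the embedding problem for rich groups of this kind reduces to the study of $C^1$ models. One then has to know whether a model can open up a given point, or change the multiplier at it.

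For some solvable groups it cannot. This was proved by Guelman and Liousse [GL], and by Bonatti, Monteverde, Navas and Rivas [BMNR], using relations such as $aba^{-1}=b^2$. Bonatti, Lodha and Triestino [BLT] deduced that several piecewise projective groups have no faithful $C^1$ action on the interval. Rigidity theorems for non-discrete groups which use no relations have, to our knowledge, required more regularity; see for example [R].

In this paper, we treat the non-solvable subgroups of $\PSL(\R)$ in class $C^1$, free groups included. For $k\in\{1,2,\ldots,\infty\}$, let $\G_k$ be the connected $k$-fold cover of $\PSL(\R)$. It acts on the $k$-fold cover $M_k$ of $\RP$. A non-abelian subgroup of $\PSL(\R)$ which acts minimally on $\RP$ is either dense or discrete, so the following theorem is an alternative.

\begin{thm}\label{denjoy}
a) If $\rho:\Delta\to\G_k$ has dense image, then the action of $\Delta$ on $M_k$ has no exceptional $C^1$ model.

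b) If $\Gamma\leq\PSL(\R)$ is discrete and acts minimally on $\RP$, then this action has an exceptional $C^1$ model.
\end{thm}

We call a subgroup $\Gamma$ of a Lie group {\em algebraic} if the matrices $\mathrm{Ad}(\gamma)$, $\gamma\in\Gamma$, have algebraic entries in some basis of the Lie algebra. For such groups much more is true.

\begin{thm}\label{rigid}
Let $\rho:\Delta\to\G_k$ have dense algebraic image, and let $(\phi,\pi)$ be a $C^1$ model. Then $\pi$ is a homeomorphism, and both $\pi$ and $\pi^{-1}$ are absolutely continuous and locally H\"older of every exponent less than $1$. Moreover, $\phi(d)$ and $\rho(d)$ have the same derivative at corresponding fixed points, for all $d\in\Delta$.
\end{thm}

The conjugacy need not be bi-Lipschitz (Remark \ref{sharp}). The absolute continuity holds in every dimension.

\begin{thm}\label{highdim}
Let $\Gamma$ be a dense algebraic subgroup of a connected simple Lie group $\G$, and let $M$ be a homogeneous space of $\G$ of positive dimension. Suppose that a homeomorphism $\pi:N\to M$ conjugates a $C^1$ action of $\Gamma$ on a manifold $N$ to the action on $M$. Then, for any Riemannian volumes, $\pi_*\mathrm{vol}_N=f\,\mathrm{vol}_M$ with $f$ and $1/f$ in $L^q_{loc}$ for all $q<\infty$.
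\end{thm}

Ghys [Gh1] classified the $C^1$ actions of irreducible higher rank lattices on the circle up to semi-conjugacy; a conjugacy was known for $C^2$ actions. We obtain it in class $C^1$.

\begin{cor}\label{lattice}
Let $\Delta$ be an irreducible lattice in a connected semisimple Lie group $L$ of real rank at least $2$, with finite center and no compact factors. Every homomorphism $\Delta\to\Diff^1_+(S^1)$ with infinite image is conjugate to a finite cover of the projective action given by a surjection $L\to\PSL(\R)$. The conjugacy has all the properties listed in Theorem \ref{rigid}.
\end{cor}

We now return to the embedding problem. For $\Gamma\leq\PSL(\R)$ and a $\Gamma$-invariant set $P\subset\RP$, let $G(\Gamma,P)$ be the group of homeomorphisms of $\RP$ which are piecewise in $\Gamma$, with finitely many breakpoints, all in $P$. If no point of $P$ is fixed by a hyperbolic element of $\Gamma$, this group already consists of $C^1$ maps.

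\begin{thm}\label{piecewise}
Let $\Gamma\leq\PSL(\R)$ act minimally on $\RP$, and let $P$ contain both fixed points of some hyperbolic element of $\Gamma$. Let $G=G(\Gamma,P)$, and let $G_z$ be the stabilizer of a point $z\in\RP$.

a) If $\Gamma$ is discrete and $P$ consists of finitely many orbits, then $G$ embeds into $\Diff^1_+(S^1)$ and $G_z$ embeds into $\Diff^1_+([0,1])$.

b) If $\Gamma$ is dense and algebraic, then neither $G$ nor $G_z$ embeds into $\Diff^1_+(N)$ for any connected one-manifold $N$.
\end{thm}

Thus, for algebraic $\Gamma$ and finitely many orbits of breakpoints, $G$ has a faithful $C^1$ action on the circle exactly when $\Gamma$ is discrete.

\begin{rem}
Part b) applies to Monod's group $H(A)$ of [Mo] whenever the ring $A$ contains an algebraic number outside $\Z$. The non-embedding theorem of [BLT] for these groups needs suitable units in $A$. Part b) also applies when $\Gamma$ has no parabolic elements at all. On the other hand, our arguments need $\Gamma$ to be non-solvable, so they do not address $PL_o(I)$ itself.
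\end{rem}

We leave the following questions open.

\medskip

{\bf Question 1.} Does Theorem \ref{rigid} hold for all dense subgroups? We use algebraicity only through the local spectral gap (Theorem \ref{gap}).

\medskip

{\bf Question 2.} In Theorem \ref{piecewise} a), is $G$ topologically conjugate to a group of $C^1$ diffeomorphisms? Our model is exceptional.

\section{Dense Subgroups and $C^1$ Actions: Review of Known Results}

We will use four results from the literature. The first is due to Breuillard and Gelander.

\begin{thm}[{[BrG]}]\label{free}
Every dense subgroup of $\PSL(\R)$ contains a dense free subgroup of rank two.
\end{thm}

The second is Theorem A of Boutonnet, Ioana and Salehi Golsefidy. It extends the spectral gap theorems of [BoG] and [BS] for compact groups.

\begin{thm}[{[BIS]}]\label{gap}
Let $\Gamma$ be a dense algebraic subgroup of a connected simple Lie group $\G$, and let $B\subset\G$ be compact with non-empty interior. There are a finite set $F\subset\Gamma$ and a constant $C$ such that
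$$\|\xi\|_{L^2(B)}\leq C\sum_{t\in F}\|\xi(t\,\cdot)-\xi\|_{L^2(B)}$$
for all $\xi\in L^2(\G)$ whose Haar integral over $B$ is zero.
\end{thm}

The third is the theorem of Ghys mentioned above; see also Section 7 of [Gh2].

\begin{thm}[{[Gh1]}]\label{ghys}
Let $\Delta$ and $L$ be as in Corollary \ref{lattice}. Every homomorphism $\Delta\to\Diff^1_+(S^1)$ with infinite image is a $C^1$ model of a finite cover of the projective action given by some surjection $L\to\PSL(\R)$.
\end{thm}

A group of homeomorphisms of an open interval is {\em locally moving} if, for each open subinterval $V$, the elements supported in $V$ have no common fixed point in $V$. Such a group acts minimally. The fourth result combines the simplicity statement and the $C^1$ rigidity theorem of [BMRT], Section 1.1.

\begin{thm}[{[BMRT]}]\label{moving}
Let $B$ be a locally moving group of compactly supported homeomorphisms of an open interval $U$. Then $[B,B]$ is simple. If $B$ itself is simple, then every action of $B$ on a line by orientation preserving $C^1$ diffeomorphisms, without a global fixed point, is a $C^1$ model of the action on $U$.
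\end{thm}

We will study a $C^1$ model through the measure $\pi_*\mathrm{Leb}$. Let a Lie group $\G$ act transitively on a Riemannian manifold $M$, and let $\Gamma\leq\G$. Let $\Omega\subset M$ be open, and let $\nu$ be a Radon measure on $\Omega$ which is positive on non-empty open sets.

\begin{defn}
Let $g\in\G$, and let $E$ be an open set with $E\cup gE$ relatively compact in $\Omega$. The {\em distortion} $\kappa(g,E)$ is the infimum of all $\kappa\geq0$ for which there is $c>0$ with
$$c\,\nu(Y)\leq\nu(gY)\leq e^{\kappa}c\,\nu(Y)\quad\text{for all Borel sets }Y\subset E.$$
\end{defn}

Thus, if $Y_1,Y_2\subset E$ have positive measure, then
\begin{equation}\label{dist}
\left|\log\frac{\nu(gY_1)}{\nu(Y_1)}-\log\frac{\nu(gY_2)}{\nu(Y_2)}\right|\leq\kappa(g,E).
\end{equation}

We consider two conditions on $\nu$. In each of them, $S\subset\Gamma$ is an arbitrary finite set, $K\subset\Omega$ is an arbitrary compact set, $s\in S$, and $E$ is an open set containing a point $x\in K$ with $sx\in K$.

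\medskip

(U) For every $\epsilon>0$ there is $\delta=\delta(S,K,\epsilon)>0$ such that $\kappa(s,E)\leq\epsilon$ whenever $\mathrm{diam}\,E\leq\delta$.

\medskip

(D) (for $M=M_k$) There are $\delta>0$ and a bounded non-decreasing function $\omega$ with $\omega(0+)=0$, depending on $S$ and $K$, such that $\kappa(s,E)\leq\omega(\nu(E))$ whenever $E$ is an interval of length at most $\delta$.

\medskip

We always take $\delta$ so small that the $\delta$-neighborhood of $K$ is relatively compact in $\Omega$. If $\nu$ has no atoms, then (D) implies (U).

\begin{lem}\label{measure}
Let $\Omega$ be $M_k$ or an open interval in it, and let $\Gamma\leq\G_k$. Suppose a group $H$ acts on $\Omega$ with a $C^1$ model $(\phi,\pi)$. Suppose also that, whenever $\gamma\in\Gamma$ and $x,\gamma x\in\Omega$, some element of $H$ acts as $\gamma$ near $x$. Then $\nu=\pi_*\mathrm{Leb}$ satisfies {\em (D)}. Its atoms are the points whose fibers are non-degenerate intervals.
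\end{lem}

{\bf Proof.} For each $s\in S$, cover the compact set $\{x\in K: sx\in K\}$ by finitely many relatively compact intervals $V\subset\Omega$, on each of which $s$ agrees with some $h\in H$. For small $\delta$, each interval $E$ as in (D) lies in one of them. For a Borel set $Y\subset E$ we have
$$\nu(sY)=\int_{\pi^{-1}(Y)}\phi(h)'(t)\,dt .$$
The set $\pi^{-1}(E)$ is an interval of length $\nu(E)$, and $\log\phi(h)'$ is bounded and uniformly continuous on $\pi^{-1}(V)$. This gives (D). The last claim is clear. $\square$

\section{Proof of Theorem \ref{denjoy} a)}

By Lemma \ref{measure}, applied with $\Omega=M_k$ and $\Gamma=\rho(\Delta)$, it suffices to prove the following.

\begin{thm}\label{atoms}
Let $\Gamma\leq\G_k$ be dense, and let $\nu$ be a measure on an open set $\Omega\subset M_k$ satisfying {\em (D)}. Then $\nu$ has no atoms.
\end{thm}

We first choose a good set of generators. A word is {\em positive} if it contains no inverses.

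\begin{lem}\label{choice}
Let $W\subset\G_k$ be a compact neighborhood of the identity. There is a finite set $S\subset\Gamma$ such that

(i) for every $g\in W$, at least two elements $s\in S$ satisfy $sg\in W$;

(ii) for all $x,y\in M_k$ and $n\geq1$, at most $4n+1$ positive words $w$ of length $n$ in $S$ satisfy $wx=y$.
\end{lem}

{\bf Proof.} By Theorem \ref{free}, there are two elements of $\Gamma$ whose images freely generate a dense subgroup of $\PSL(\R)$. They generate a free group $\Lambda_0$, and $\Lambda_0Z$ is dense in $\G_k$, where $Z$ is the center. Since $\G_k$ is perfect, the commutator subgroup of any dense subgroup is dense. Hence $\Lambda=[\Lambda_0,\Lambda_0]=[\Lambda_0Z,\Lambda_0Z]$ is dense, and so is $[\Lambda,\Lambda]$. The group $\Lambda$ is free of infinite rank. Let $e_1,e_2,\ldots$ be a basis.

By compactness, we can cover $W$ by open sets $V_1,\ldots,V_m$ and find non-empty open sets $O_j$ with $O_jV_j\subset W$. Choose $s_i\in e_i[\Lambda,\Lambda]$, $1\leq i\leq 2m$, so that $s_{2j-1},s_{2j}\in O_j$. The set $S=\{s_1,\ldots,s_{2m}\}$ satisfies (i).

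The group $\langle S\rangle$ is free and surjects onto $\Z^{2m}$, so $S$ is a basis of it. The stabilizer of $x$ in $\G_k$ is solvable, so it meets $\langle S\rangle$ in a cyclic group $\langle z\rangle$. If $w_0$ and $w$ are two words as in (ii), then $w_0^{-1}w=z^j$ has length at most $2n$. If $z\neq1$, this forces $|j|\leq 2n$, and if $z=1$ then $w=w_0$. This proves (ii). $\square$

\medskip

{\bf Proof of Theorem \ref{atoms}.} Write $\ell(x)=\nu(\{x\})$, and suppose that $\ell(p)>0$. Choose a compact neighborhood $W$ of the identity such that $K=Wp$ lies in $\Omega$. Let $S$ be given by Lemma \ref{choice}, and let $\delta,\omega$ be given by (D) for $S$ and $K$.

For each $g\in W$, fix two elements $s\in S$ with $sg\in W$. Define a Markov chain in $W$ by $g_0=1$ and $g_{n+1}=s_{n+1}g_n$, where $s_{n+1}$ is one of the two elements fixed for $g_n$, each with probability $1/2$. Put $q_n=g_np\in K$. By (D), all the points $q_n$ are atoms.

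By (ii), $q_n$ takes any given value with probability at most $(4n+1)2^{-n}$. Since $\sum_{x\in K}\ell(x)\leq\nu(K)$, Jensen's inequality gives
\begin{equation}\label{upper}
\E\log\ell(q_n)\leq\log\E\,\ell(q_n)\leq-n\log2+\log\big((4n+1)\nu(K)\big).
\end{equation}

We now bound the left-hand side from below. Choose $\eta>0$ with $\omega(\eta)\leq1/10$. Let $A$ be the finite set of points $a\in K$ with $\ell(a)\geq\eta$. Choose $T\geq1$ with
$$|A|\,(4T+1)\,2^{-T}\sup\omega\leq1/10 .$$
Then choose $\delta_1\in(0,\delta]$ such that the following hold:

\medskip

(a) every interval of length at most $\delta_1$ which meets $K$ and avoids $A$ has measure at most $\eta$;

(b) for each $a\in A$, any two distinct points of the finite set
$$\{w^{-1}a: w\text{ is a positive word of length }T\}$$
are at distance more than $\delta_1$.

\medskip

\noindent To see that (a) can be arranged, suppose that a sequence of intervals meeting $K$, each of measure greater than $\eta$, shrinks to a point $x$. Then $x\in K$. The measure of the punctured neighborhoods of $x$ tends to zero, so $\ell(x)\geq\eta$ and the intervals eventually contain $x$. Hence they meet $A$.

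Finally, choose an open interval $I\ni p$ such that $gI$ has length at most $\delta_1$ for all $g\in W$, and put $I_n=g_nI$. Since $W$ is compact, $\nu(I_n)$ lies between two positive constants. Applying (\ref{dist}) to the subsets $\{q_j\}$ and $I_j$ of $I_j$, we get
$$\log\frac{\ell(q_{j+1})}{\ell(q_j)}\geq\log\frac{\nu(I_{j+1})}{\nu(I_j)}-\omega(\nu(I_j)).$$
Summing over $j$, we obtain a constant $C$ such that
\begin{equation}\label{lower}
\log\ell(q_n)\geq-C-\sum_{j<n}\omega(\nu(I_j))\quad\text{for all }n.
\end{equation}

Let $j\geq T$, and condition on the chain up to time $j-T$. Then $I_j=wI_{j-T}$, where the positive word $w$ of length $T$ takes any given value with probability at most $2^{-T}$. For $a\in A$, we have $a\in I_j$ only if $w^{-1}a\in I_{j-T}$. By (b), this determines the point $w^{-1}a$, and by (ii) it leaves at most $4T+1$ words $w$. So $I_j$ meets $A$ with probability at most $|A|(4T+1)2^{-T}$. Together with (a), this gives $\E\,\omega(\nu(I_j))\leq1/5$.

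Now (\ref{lower}) yields $\E\log\ell(q_n)\geq-n/5-O(1)$. Since $\log2>1/5$, this contradicts (\ref{upper}). $\square$

\medskip

Here is the idea behind the proof. A dense group can move a small interval in exponentially many ways while keeping its size essentially fixed. Along a typical such path, a $C^1$ model distorts the interval by $e^{\epsilon n}$ at most. A gap inside the interval would therefore have exponentially many images of length at least about $e^{-\epsilon n}$, and there is no room for them. The abundance of bounded paths is the phenomenon behind the non-amenability theorem of Carri\`ere and Ghys [CG]. The use of random compositions to control $C^1$ distortion comes from Deroin, Kleptsyn and Navas [DKN].

\section{Proof of Theorems \ref{rigid} and \ref{highdim}}

We will need a form of Theorem \ref{gap} which involves only the values of a function on $B$. We normalize the Haar measure so that $B$ has measure one, and write $\overline{\xi}$ for the mean of $\xi$ over $B$.

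\begin{lem}\label{inside}
Let $\Gamma$, $\G$ and $B$ be as in Theorem \ref{gap}. There are a finite set $S\subset\Gamma$ and a constant $C_0$ such that, for all $\xi\in L^2(B)$,
$$\|\xi-\overline{\xi}\|_{L^2(B)}\leq C_0\sum_{s\in S}\|\xi(s\,\cdot)-\xi\|_{L^2(B\cap s^{-1}B)} .$$
\end{lem}

{\bf Proof.} We may assume that $\overline{\xi}=0$. Since $\Gamma$ is dense and $FB$ is compact, there is a Borel map $\tau:FB\cup B\to\Gamma$ with finitely many values such that $\tau(y)y\in B$ for all $y$, and $\tau=1$ on $B$. Extend $\xi$ to $FB$ by $\xi(y)=\xi(\tau(y)y)$, and by zero elsewhere. For $g\in B$ and $t\in F$ we have $\xi(tg)=\xi(sg)$, where $s=\tau(tg)t$ and $sg\in B$. Apply Theorem \ref{gap}, and let $S$ consist of the finitely many elements $s$ which occur. $\square$

\begin{thm}\label{density}
Let $\Gamma$ be a dense algebraic subgroup of a connected simple Lie group $\G$, and let $M$ be a homogeneous space of $\G$ of dimension $d\geq1$. Let $\nu$ be a measure on an open set $\Omega\subset M$ satisfying {\em (U)}. Then $\nu=f\,\mathrm{vol}$, with $f$ and $1/f$ in $L^q_{loc}(\Omega)$ for all $q<\infty$.
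\end{thm}

{\bf Proof.} Fix $x_0\in\Omega$ and $q>1$. Let $B$ be a compact neighborhood of the identity such that $K=Bx_0$ lies in $\Omega$. Let $S$ and $C_0$ be as in Lemma \ref{inside}. Choose $\epsilon>0$ with
$$C_0|S|(e^{q\epsilon}-1)\leq1/10 .$$
Write $D(x,r)$ for the open ball in $M$, and put $D_r=D(x_0,r)$. Since $B$ is compact, there is $C_1$ such that
\begin{equation}\label{balls}
D(gx_0,r/C_1)\subset gD_r\subset D(gx_0,C_1r)
\end{equation}
for all $g\in B$ and all small $r$. By (U), we can fix a small $r_0$ such that $\kappa(s,gD_{r_0})\leq\epsilon$ whenever $s\in S$ and $g,sg\in B$. For $r<r_0$, consider the function
$$\Phi_r(g)=\frac{\nu(gD_r)}{\nu(gD_{r_0})},\qquad g\in B .$$
It is measurable, and for fixed $r$ it lies between two positive constants. By (\ref{dist}),
$$|\log\Phi_r(sg)-\log\Phi_r(g)|\leq\epsilon\quad\text{whenever }s\in S\text{ and }g,sg\in B .$$
The point is that this bound does not depend on $r$.

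Let $\xi$ be any of the three functions $\Phi_r$, $\Phi_r^q$, $\Phi_r^{-q}$. Then $|\xi(sg)-\xi(g)|\leq(e^{q\epsilon}-1)\xi(g)$ for such $s$ and $g$. So Lemma \ref{inside} gives $\|\xi-\overline{\xi}\|_2\leq\|\xi\|_2/10$, and hence $\|\xi-\overline{\xi}\|_2\leq\overline{\xi}/9$. By Chebyshev's inequality, $|\xi-\overline{\xi}|\leq\overline{\xi}/2$ outside a set of measure at most $4/81$. Some $g\in B$ satisfies this for all three functions at once. Comparing their values at that point, we get
\begin{equation}\label{moments}
\overline{\Phi_r^{\,q}}\leq2^{q+1}\big(\overline{\Phi_r}\big)^{q},\qquad
\overline{\Phi_r^{-q}}\leq2^{q+1}\big(\overline{\Phi_r}\big)^{-q}.
\end{equation}

The map $g\mapsto gx_0$ is a submersion. So it sends the Haar measure on $B$ to a measure with bounded density on $K$, and this density is bounded below on some open neighborhood $V$ of $x_0$. The denominator of $\Phi_r$ lies between two positive constants independent of $r$. By (\ref{balls}) and Fubini's theorem, $\overline{\Phi_r}/r^d$ stays between two positive constants as $r\to0$. Therefore (\ref{balls}) and (\ref{moments}) show that the functions
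$$f_r(x)=\frac{\nu(D(x,r))}{\mathrm{vol}(D(x,r))}$$
satisfy $\int_V(f_r^{\,q}+f_r^{-q})\,d\,\mathrm{vol}\leq C_2$ for all small $r$, where $C_2$ does not depend on $r$.

As $r\to0$, the measures $f_r\,\mathrm{vol}$ converge weakly to $\nu$ on $V$. The bound in $L^q$ implies that $\nu=f\,\mathrm{vol}$ on $V$, with $f\in L^q(V)$. By Lebesgue's differentiation theorem, $f_r\to f$ almost everywhere on $V$. Fatou's lemma then gives $1/f\in L^q(V)$. $\square$

\medskip

{\bf Proof of Theorem \ref{highdim}.} Let $\nu=\pi_*\mathrm{vol}_N$. For $s\in\Gamma$, the number $\nu(sY)$ is the integral over $\pi^{-1}(Y)$ of the Jacobian of $s$ acting on $N$. This Jacobian is continuous and positive, and $\pi^{-1}$ is continuous. Hence $\nu$ satisfies (U), and Theorem \ref{density} applies. $\square$

\medskip

{\bf Proof of Theorem \ref{rigid}.} By Lemma \ref{measure} and Theorem \ref{atoms}, the measure $\nu=\pi_*\mathrm{Leb}$ satisfies (D) and has no atoms. So $\pi$ is a homeomorphism, and $\nu$ satisfies (U). By Theorem \ref{density}, $\nu=f\,dx$ with $f^{\pm1}\in L^q_{loc}$ for all $q$. In particular, $\pi$ and $\pi^{-1}$ are absolutely continuous. For intervals $E$ in a fixed compact set, H\"older's inequality gives
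\begin{equation}\label{holder}
C_q^{-1}|E|^{1+1/q}\leq\nu(E)\leq C_q|E|^{1-1/q}\quad\text{for all }q>1.
\end{equation}
Since $\nu(E)=|\pi^{-1}(E)|$, this is the claimed H\"older regularity.

Suppose that $\rho(d)\neq1$ fixes a point $p$. Replacing $d$ by its inverse if necessary, we find an interval $J$ with endpoint $p$ which $\rho(d)$ contracts to $p$. Then $|\rho(d)^nJ|^{1/n}$ tends to the derivative of $\rho(d)$ at $p$. Likewise, $\nu(\rho(d)^nJ)^{1/n}$ tends to the derivative of $\phi(d)$ at $\pi^{-1}(p)$. By (\ref{holder}), the two limits agree. If $\rho(d)=1$, then $\phi(d)=1$ as well. $\square$

\medskip

{\bf Proof of Corollary \ref{lattice}.} By Theorem \ref{ghys}, the action is a $C^1$ model of some $\rho:\Delta\to\G_k$, with $k$ finite, which lifts the restriction of a surjection $L\to\PSL(\R)$. Since $\Delta$ is irreducible and $L$ has rank at least $2$, the image of $\Delta$ in $\PSL(\R)$ is dense. Hence $\rho(\Delta)$ is dense in $\G_k$. It is algebraic by Margulis' arithmeticity theorem [Ma]. Now apply Theorem \ref{rigid}. $\square$

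\begin{rem}\label{sharp}
In Theorem \ref{rigid}, $\pi^{-1}$ need not be Lipschitz. Let $\Gamma\leq\PSL(\R)$ be finitely generated, with word length $|\cdot|$. Choose continuous functions $v_n:\RP\to[0,n]$ with maximum $n$, and put
$$u_n(x)=\max_{\gamma\in\Gamma}\big(v_n(\gamma x)-|\gamma|/n^2\big).$$
Only the elements with $|\gamma|\leq n^3$ matter. So $u_n$ is continuous, $u_n\geq v_n$, and $|u_n\circ s-u_n|\leq1/n^2$ for every generator $s$. If the supports of the $v_n$ are chosen small enough one after another, then $u=\sum u_n$ satisfies $\int e^u\,dx<\infty$. The Radon--Nikodym derivatives of the generators with respect to $e^u\,dx$ are continuous and positive. Thus $\Gamma$ acts by $C^1$ diffeomorphisms in the coordinate given by this measure, while $e^u$ is not essentially bounded.
\end{rem}

\section{Groups of piecewise projective homeomorphisms}

In this section we will prove Theorem \ref{piecewise} and Theorem \ref{denjoy} b).

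\medskip

{\bf Proof of Theorem \ref{piecewise} b).} We work on the line $M_\infty$. Let $\gamma_0\in\Gamma$ be a hyperbolic element with both fixed points in $P$. Let $\Sigma\subset\G_\infty$ consist of those lifts of the $\Gamma$-conjugates of $\gamma_0$ which have fixed points. The group $\Gamma_0=\langle\Sigma\rangle$ is algebraic. It is also dense, because its closure is a normal subgroup of $\G_\infty$ which is not central.

By a {\em bump} we mean a homeomorphism of $M_\infty$ which agrees with some $\sigma\in\Sigma$ between two consecutive fixed points of $\sigma$ and is the identity elsewhere. Let $B$ be the group generated by all bumps. On any compact set, each $\sigma\in\Sigma$ agrees with a product of bumps. Hence each element of $\Gamma_0$ agrees on any compact set with an element of $B$. Since $\Gamma$ is dense, every point is moved by bumps of arbitrarily small support. So $B$ is locally moving.

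For an open interval $U$, let $B_U$ be the group of elements of $B$ with compact support in $U$, and let $H_U=[B_U,B_U]$. By Theorem \ref{moving}, $H_U$ is simple. We claim that:

\medskip

$(*)$ if $g\in B$ and $x,gx\in U$, then some element of $H_U$ agrees with $g$ near $x$.

\medskip

\noindent Indeed, let $K\subset U$ be a compact interval with $x$ and $gx$ in its interior. Since $B$ is locally moving, some $c\in B$ fixes $K$ pointwise and carries the support of $g$ into a compact subset of $U$. Then $g_1=cgc^{-1}$ lies in $B_U$ and agrees with $g$ near $x$. Let $K_1\subset U$ be a compact interval containing $K$ and the support of $g_1$. Choose $b\in B_U$ with $bK_1\cap K_1=\emptyset$. The commutator $g_1bg_1^{-1}b^{-1}$ agrees with $g_1$ on $K_1$, which proves $(*)$.

Applying $(*)$ to subintervals, we see that $H_U$ is locally moving on $U$. If $U$ projects injectively into $\RP\setminus\{z\}$, then $H_U$ is identified with a subgroup of $G_z$. So it suffices to show that no $H_U$ has a faithful action $\phi$ by orientation preserving $C^1$ diffeomorphisms of a connected one-manifold.

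We first reduce to the case of a line. Suppose that $H_U$ acts faithfully on the circle. Let $U_1,U_2\subset U$ be disjoint open intervals, and put $H_i=H_{U_i}$. If $H_1$ has a finite orbit, then it has a fixed point, since it is infinite and simple. Otherwise, $H_1$ has a unique minimal set $X$, and $H_2$ preserves $X$ because it commutes with $H_1$. Choose a non-trivial $a\in H_2$ and a conjugate $a_1$ of it in $H_2$ whose support in $U_2$ is disjoint from that of $a$. They commute, so $\phi(aa_1^{-1})$ has rotation number zero. Its fixed set is non-empty, closed and $H_1$-invariant, so it contains $X$. By simplicity, $H_2$ fixes $X$ pointwise. Thus, after shrinking $U$, we may assume that $H_U$ has a fixed point on the circle.

In all cases, we now restrict $\phi$ to a component of the complement of its global fixed set. This is an action on a line without a global fixed point. By Theorem \ref{moving}, it is a $C^1$ model of the action on $U$, with some map $\pi$. By $(*)$ and Lemma \ref{measure}, the measure $\nu=\pi_*\mathrm{Leb}$ satisfies (D) for $\Gamma_0$ on $\Omega=U$. By Theorems \ref{atoms} and \ref{density}, $\pi$ is a homeomorphism and (\ref{holder}) holds.

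We finish with the obstruction used in [BLT]. Let $p\in U$ be the left endpoint of the support of a bump. By $(*)$, some $h\in H_U$ is the identity just to the left of $p$ and contracts an interval $J=[p,p']$ to $p$ as a hyperbolic map. Since $\phi(h)$ is $C^1$ and is the identity on one side of $\pi^{-1}(p)$, its derivative there is $1$. Hence $\nu(h^nJ)^{1/n}\to1$. But $|h^nJ|$ decays exponentially, which contradicts (\ref{holder}). $\square$

\medskip

{\bf Proof of Theorem \ref{piecewise} a).} We use a blow-up in the tradition of [D] and [GS]. Identify $\RP$ with the unit circle in $\mathbb{C}$, and let $g'$ denote the derivative with respect to arc length. Let $Q$ be the set of points of $P$ fixed by hyperbolic elements of $\Gamma$. It is dense and $G$-invariant. Outside $Q$, the two one-sided derivatives of any $g\in G$ agree, because two adjacent pieces differ there by a parabolic or trivial element.

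Since $\Gamma$ is discrete, all hyperbolic elements fixing $q\in Q$ have the same second fixed point $q^*$. Put $\ell(q)=|q-q^*|^2$. For $\gamma\in\Gamma$ we have
\begin{equation}\label{ratio}
\ell(\gamma q)=\gamma'(q)\,\gamma'(q^*)\,\ell(q).
\end{equation}
We claim that $\sum_{q\in Q}\ell(q)<\infty$. If $t$ is the hyperbolic distance from the center of the disk to the geodesic $(q,q^*)$, then $|q-q^*|=2/\cosh t$. These geodesics form finitely many $\Gamma$-orbits, and each is the axis of a hyperbolic element. So the point of $(q,q^*)$ nearest to the center is within a bounded distance of some point $\gamma0$ of the orbit of the center. By discreteness, each $\gamma0$ serves boundedly many $q$. The claim follows from the convergence of the Poincar\'e series $\sum_\gamma e^{-2\,\mathrm{dist}(0,\gamma0)}$.

Replace each $q\in Q$ by a closed interval $J_q$ of length $\ell(q)$. This gives a circle $N$ in which the intervals $J_q$ have full measure, and a collapsing map $\pi:N\to\RP$. Let $A_q:[0,1]\to J_q$ be the increasing affine map. Fix two smooth flows $\alpha_t$ and $\beta_t$ on $[0,1]$, supported in $[0,1/3]$ and $[2/3,1]$ respectively, with $\alpha_t'(0)=e^t=\beta_t'(1)$. For $g\in G$ and $q\in Q$, put
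$$u^{\pm}(g,q)=2\log g'(q^{\pm})-\log\frac{\ell(gq)}{\ell(q)},$$
where $g'(q^-)$ and $g'(q^+)$ are the left and right derivatives. Define $\phi(g)$ on $J_q$ by
$$\phi(g)=A_{gq}\circ\alpha_{u^-(g,q)}\circ\beta_{u^+(g,q)}\circ A_q^{-1},$$
and as $\pi^{-1}g\pi$ at all other points. The flows commute, and $u^{\pm}(gh,q)=u^{\pm}(g,hq)+u^{\pm}(h,q)$. Hence $\phi$ is a faithful action of $G$ by homeomorphisms of $N$.

Fix $g\in G$. Define $f:N\to\R$ to be $\log\phi(g)'$ on each $J_q$, and $2\log g'(\pi y)$ at all other points $y$. At the left and right endpoints of $J_q$, the function $f$ takes the values $2\log g'(q^-)$ and $2\log g'(q^+)$. So $f$ is continuous on the complement of the interiors of the $J_q$. It is also continuous on each $J_q$.

If $g$ agrees near $q$ with $\gamma\in\Gamma$, then (\ref{ratio}) gives
$$u^{\pm}(g,q)=\log\gamma'(q)-\log\gamma'(q^*)=O(\ell(q)^{1/2}).$$
This applies to all but finitely many $q$, and only finitely many $\gamma$ occur. Thus the oscillation of $f$ on $J_q$ tends to zero as $\ell(q)\to0$. It follows that $f$ is continuous on $N$.

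The intervals $J_q$ have full measure and are permuted by $\phi(g)$. Therefore $|\phi(g)E|=\int_Ee^f$ for every arc $E$, and $\phi(g)$ is a $C^1$ diffeomorphism. Finally, $\phi(G_z)$ preserves $\pi^{-1}(z)$. Cutting $N$ along this fiber gives a faithful $C^1$ action of $G_z$ on a closed interval. $\square$

\medskip

{\bf Proof of Theorem \ref{denjoy} b).} A discrete group acting minimally on $\RP$ contains a hyperbolic element. Let $P$ be the union of the orbits of its two fixed points. The restriction to $\Gamma$ of the action just constructed is an exceptional $C^1$ model. $\square$

\vspace{1cm}

{\bf R e f e r e n c e s}

\bigskip

[Ak] Akhmedov, A. \ {\em Girth Alternative for subgroups of $PL_o(I)$.} \ arXiv:1105.4908.

\medskip

[BS] Benoist, Y., de Saxc\'e, N. \ {\em A spectral gap theorem in simple Lie groups.} \ Invent. Math. {\bf 205} (2016).

\medskip

[BLT] Bonatti, C., Lodha, Y., Triestino, M. \ {\em Hyperbolicity as an obstruction to smoothability for one-dimensional actions.} \ Geom. Topol. {\bf 23} (2019).

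\medskip

[BMNR] Bonatti, C., Monteverde, I., Navas, A., Rivas, C. \ {\em Rigidity for $C^1$ actions on the interval arising from hyperbolicity I: solvable groups.} \ Math. Z. {\bf 286} (2017).

\medskip

[BoG] Bourgain, J., Gamburd, A. \ {\em On the spectral gap for finitely-generated subgroups of $SU(2)$.} \ Invent. Math. {\bf 171} (2008).

\medskip

[BIS] Boutonnet, R., Ioana, A., Salehi Golsefidy, A. \ {\em Local spectral gap in simple Lie groups and applications.} \ Invent. Math. {\bf 208} (2017).

\medskip

[BrG] Breuillard, E., Gelander, T. \ {\em On dense free subgroups of Lie groups.} \ J. Algebra {\bf 261} (2003).

\medskip

[BMRT] Brum, J., Matte Bon, N., Rivas, C., Triestino, M. \ {\em Locally moving groups and laminar actions on the line.} \ arXiv:2104.14678.

\medskip

[CG] Carri\`ere, Y., Ghys, \'E. \ {\em Relations d'\'equivalence moyennables sur les groupes de Lie.} \ C. R. Acad. Sci. Paris S\'er. I Math. {\bf 300} (1985).

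\medskip

[D] Denjoy, A. \ {\em Sur les courbes d\'efinies par les \'equations diff\'erentielles \`a la surface du tore.} \ J. Math. Pures Appl. {\bf 11} (1932).

\medskip

[DKN] Deroin, B., Kleptsyn, V., Navas, A. \ {\em Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire.} \ Acta Math. {\bf 199} (2007).

\medskip

[Gh1] Ghys, \'E. \ {\em Actions de r\'eseaux sur le cercle.} \ Invent. Math. {\bf 137} (1999).

\medskip

[Gh2] Ghys, \'E. \ {\em Groups acting on the circle.} \ Enseign. Math. {\bf 47} (2001).

\medskip

[GS] Ghys, \'E., Sergiescu, V. \ {\em Sur un groupe remarquable de diff\'eomorphismes du cercle.} \ Comment. Math. Helv. {\bf 62} (1987).

\medskip

[GL] Guelman, N., Liousse, I. \ {\em $C^1$-actions of Baumslag--Solitar groups on $S^1$.} \ Algebr. Geom. Topol. {\bf 11} (2011).

\medskip

[Ma] Margulis, G. \ {\em Discrete Subgroups of Semisimple Lie Groups.} \ Springer, 1991.

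\medskip

[Mo] Monod, N. \ {\em Groups of piecewise projective homeomorphisms.} \ Proc. Natl. Acad. Sci. USA {\bf 110} (2013).

\medskip

[N] Navas, A. \ {\em Group actions on 1-manifolds: a list of very concrete open questions.} \ Proceedings of the ICM 2018, arXiv:1712.06462.

\medskip

[R] Rebelo, J. \ {\em Ergodic and rigidity properties for certain subgroups of $\mathrm{Diff}^{\omega}(S^1)$.} \ Ann. Sci. \'Ecole Norm. Sup. {\bf 32} (1999).

\end{document}
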